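\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Critical Dirac equations with negative parameter]{Infinitely many solutions of the spinorial Brezis--Nirenberg problem for every negative parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the multiplicity of solutions of
$$D\psi=\la\psi+|\psi|^{\frac{2}{n-1}}\psi$$
on a closed Riemannian spin manifold of dimension $n\ge4$, where $D$ is the Dirac operator and $\la$ is any negative constant or smooth negative function. We prove that there are infinitely many solutions. More precisely, for every large power of two $k$ there is a solution whose energy equals that of $k$ standard bubbles, up to $O(k^{-1/(n-2)})$. No symmetry, genericity or invertibility is assumed. This answers, for negative parameters, a question of Bartsch and Xu. The proof combines a compactness theorem for a penalized equation, an interaction estimate for long chains of bubbles, and an intersection argument in the space of positions and scales. It needs no classification of the solutions of the limiting equation.
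\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian spin manifold, with spinor bundle $\Sigma M$ and Dirac operator $D$. We are concerned with the spinorial Brezis--Nirenberg problem
\begin{equation}\tag{$P_\la$}\label{P}
D\psi=\la\psi+|\psi|^{p-2}\psi\quad\text{on }M,\qquad p:=\frac{2n}{n-1},
\end{equation}
where $n=\dim M$ and $p$ is the critical exponent for the embedding of $H^{1/2}$. Our standing hypothesis is
\begin{equation}\tag{\textbf{A}}\label{A}
n\ge4,\qquad \la\in C^\infty(M),\qquad \la<0\ \text{ on }M.
\end{equation}
In particular, $\la$ may be a negative eigenvalue of $D$.

Put $q:=\frac{2n}{n+1}$, $\omega_n:=\operatorname{vol}(\mathbb S^n)$ and $S:=(n/2)^n\omega_n$. Let $G_0(v)=-\omega_{n-1}^{-1}|v|^{-n}v\,\cdot$ be the fundamental solution of the Euclidean Dirac operator. Hijazi's inequality on the sphere \cite{Hi}, in the variational form of Ammann \cite{Am}, becomes after stereographic projection
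\begin{equation}\label{sharp}
\int_{\R^n}\ip{G_0*\phi}{\phi}\le S^{-1/n}\|\phi\|_q^2\qquad\text{for all }\phi\in L^q(\R^n).
\end{equation}
The limiting problem $D\Psi=|\Psi|^{p-2}\Psi$ in $\R^n$ is solved by the standard bubbles
\begin{equation}\label{bubble}
\Psi_\xi(v)=n^{\frac{n-1}2}(1+|v|^2)^{-\frac n2}(1-v)\cdot\xi,\qquad |\xi|=1.
\end{equation}
The spinors $\Phi_\xi:=D\Psi_\xi$ satisfy $\int|\Phi_\xi|^q=\int\ip{\Psi_\xi}{\Phi_\xi}=S$, so they are extremal in \eqref{sharp}. The limiting problem has many other solutions \cite{Ma,Xu}, and these have not been classified.

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{A}. There are constants $h_0$ and $C$, depending on the spin manifold and on $\la$, with the following property. For every $k=2^h$ with $h\ge h_0$, problem \eqref{P} has a solution $\psi_k\in C^1(M,\Sigma M)$ with
$$\Big|\int_M|\psi_k|^p-kS\Big|\le Ck^{-\frac1{n-2}}.$$
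In particular, \eqref{P} has infinitely many solutions with pairwise different energies.
\end{theorem}

For constant $\la$, problem \eqref{P} was first studied by Isobe \cite{Is}, who found a solution when $n\ge4$ and $\la>0$ is not an eigenvalue. Bartsch and Xu \cite{BX} obtained a least energy solution for all $\la>0$ and $n\ge2$. For arbitrary real $\la$ they showed that the number of $\mathbb S^1$-orbits of solutions is at least the number of eigenvalues of $D$ in $\big(\la,\la+(S/\operatorname{vol}M)^{1/n}\big)$. This number is finite, and it may be zero. At the end of \cite[Section 2]{BX} they ask whether \eqref{P} admits analogues of the multiplicity theorems for the scalar Brezis--Nirenberg problem, among them that of Devillanova and Solimini \cite{DS}, which gives infinitely many solutions in dimensions at least seven. Theorem \ref{main} gives an affirmative answer for every negative $\la$. The restriction $n\ge4$ arises in the same way as the restriction in \cite{DS}. We make no claim for $n\le3$ or for $\la\ge0$. For $\la=0$, infinitely many solutions on the round sphere were found in \cite{Ma} by means of symmetries, and noncompactness phenomena are studied in \cite{WX}.

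The sign of $\la$ matters. For $\la>0$ the linear term lowers the energy of a small bubble, and this is what restores compactness in \cite{Is,BX}. For $\la<0$ a bubble lowers its energy by shrinking. The scalar counterpart is the problem of Bahri and Brezis \cite{BB} (see \cite{CM} for recent work), which is classically approached by the topological method of Bahri and Coron \cite{BC}. That method uses the fact that all positive bubbles have the same energy. For spinors there is no positivity, and the levels at which the Palais--Smale condition fails are unknown.

The proof has three parts, all carried out for the dual functional.

First, we subtract from the functional a small multiple of the mass carried by very large values of the spinor. In the Pohozaev identity this penalty has the same sign as the linear term. By adapting the method of \cite{DS}, we show that it creates no new concentrating solutions. The outcome is a deformation under which a concentrated spinor stays concentrated until its energy has dropped by a definite amount.

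Second, we sweep out $M$ by one-dimensional fibres and place $k$ bubbles on a common fibre. The interaction of two spinorial bubbles has no fixed sign. We construct a rapidly rotating spinor field, reminiscent of Nash's spirals, which makes all nearby bubbles on a fibre attract each other.

Third, we show that this family cannot be deformed away from a set of spinors consisting of $k$ bubbles with prescribed positions and scales. The binary trees used here come from Gromov's proof of the waist theorem \cite{Gr}; see also \cite{Gu,KV}. Zhang \cite{Zh} recently used such trees, together with peaks on circles, to bound minimax levels of a subcritical Schr\"odinger equation from below. There the loss of compactness is handled by the quantization of energy. We instead treat the scale as an additional coordinate.

Section \ref{pre} collects the facts we need about the dual functional. Section \ref{comp} contains the compactness results and the deformation. The interaction estimates are proved in Section \ref{KER}, and Theorem \ref{main} in Section \ref{mult}. Two standard facts about Dirac equations are verified in Section \ref{app}.

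\medskip
\noindent{\bf Notation:} $\ip\cdot\cdot$ is the metric on $TM$ or the real part of the Hermitian product on $\Sigma M$. Clifford multiplication by a vector $e$ is skew, and $e\cdot e\cdot=-|e|^2$. We write $d$ for the distance, $\|\cdot\|_r$ for the $L^r$ norm, and $\gamma:=S/(2n)$. Note that $2/q=1+1/n$. We fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

\section{Preliminaries}\label{pre}

\noindent{\bf The dual functional.}
Let $L=D-\la$ and let $\Pi$ be the $L^2$ projection onto $\ker L$. Let $G$ be the operator which inverts $L$ on $(\ker L)^\perp$ and vanishes on $\ker L$. By elliptic theory, $G$ maps $L^r$ to $W^{1,r}$ for $1<r<\infty$. Hence it is bounded as an operator
\begin{equation}\label{map}
G:L^{r_*}\to L^r,\qquad \frac1{r_*}:=\frac1r+\frac1n,\qquad \frac n{n-1}<r<\infty .
\end{equation}
In particular $p_*=q$. On $X:=\{\phi\in L^q:\Pi\phi=0\}$ we consider, as in \cite{Is},
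$$J(\phi)=\frac1q\|\phi\|_q^q-\frac12Q(\phi),\qquad Q(\phi):=\int_M\ip{G\phi}\phi .$$
If $\phi$ is a critical point, then $\psi:=|\phi|^{q-2}\phi\in G\phi+\ker L$. Thus $\psi$ solves \eqref{P}, and $J(\phi)=\frac1{2n}\int|\psi|^p$. By Lemma \ref{reg} and Schauder theory, $\psi\in C^1$. Since $Q(\phi)\le C\|\phi\|_q^2$, we can fix $w_0\in(0,S/4]$ such that
\begin{equation}\label{w0}
Q(\phi)\le\|\phi\|_q^q\qquad\text{for all $\phi\in L^q$ with }\|\phi\|_q^q\le w_0 .
\end{equation}

\medskip
\noindent{\bf The Green kernel.}
For nearby points $x\ne x'$, let $P$ be parallel transport along the geodesic from $x'$ to $x$, and let $e$ be the unit velocity of that geodesic at $x$. Put
$$K(x,x')=-\omega_{n-1}^{-1}\,d(x,x')^{1-n}\,e\cdot P,$$
cut off smoothly inside the injectivity radius. Since $L_xK=\delta_{x'}+O(d^{1-n})$, the usual parametrix construction gives
\begin{equation}\label{kernel}
G(x,x')=K(x,x')+O(d^{2-n}),\qquad |K|+d\,|\nabla K|\le Cd^{1-n}.
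\end{equation}
In normal coordinates we always trivialize $\Sigma M$ by radial parallel transport. The kernel of $Q$ with respect to $dv\,dv'$ is then
\begin{equation}\label{normal}
G_0(v-v')+O\big((|v|+|v'|)\,|v-v'|^{1-n}\big).
\end{equation}

\medskip
\noindent{\bf Separation in space and in size.}
The next lemma is a form of Lions' concentration-compactness principle \cite{Li}.

\begin{lemma}\label{cc}
Let $(\phi_j)$ and $(\phi_j')$ be bounded in $L^q$.
\begin{itemize}
\item[(i)] Suppose that $\phi_j\to0$ in $L^1$ and $|\phi_j|^q\rightharpoonup\nu$, where no atom of $\nu$ has mass greater than $a$. Then $\limsup Q(\phi_j)\le(a/S)^{1/n}\nu(M)$.
\item[(ii)] Suppose that $|\phi_j|\le a_j$, that $|\phi'_j|\ge a_j'$ wherever $\phi_j'\ne0$, and that $a_j/a_j'\to0$. Then $\int\ip{G\phi_j}{\phi_j'}\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Given $\delta>0$, split $M$ into finitely many sets $U_l$ of diameter at most $\delta$ with $\nu(\partial U_l)=0$ and $\nu(U_l)\le a+\delta$. The mixed terms of $Q$ between different sets tend to zero. Indeed, thin neighbourhoods of the boundaries carry little mass, and outside them the kernel is bounded while $\|\phi_j\|_1\to0$. By \eqref{sharp}, \eqref{normal} and the Hardy--Littlewood--Sobolev inequality, the diagonal terms contribute at most $(S^{-1/n}+C\delta)\sum_l\nu(U_l)^{1+1/n}$ in the limit. Now let $\delta\to0$.

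(ii) Take $1<q_2<q<q_1$ with $1/q_1+1/q_2=2/q$. By \eqref{map}, the integral is bounded by $C\|\phi_j\|_{q_1}\|\phi'_j\|_{q_2}\le C(a_j/a_j')^{1-q/q_1}$.
\end{proof}

\noindent{\bf Small potentials.}
The operators $D-i$ and $L+\Pi$ are invertible, and their inverses satisfy \eqref{map}. H\"older's inequality and a Neumann series give the following.

\begin{lemma}\label{small}
Let $L_0$ be one of these two operators and let $\frac n{n-1}<r<\infty$. If $\|U\|_n$ is small enough, depending on $r$, then for each $F\in L^{r_*}$ the equation $(L_0-U)\psi=F$ has a unique solution in $L^r$, and $\|\psi\|_r\le C\|F\|_{r_*}$.
\end{lemma}

By uniqueness, the solutions obtained for different exponents coincide.

\medskip
\noindent{\bf Merging balls.}
A union of at most $N_0$ balls of small radius $\rho$ can be covered by at most $N_0$ balls, with radii in $[\rho,C(N_0)\rho]$, whose doubles are disjoint. To see this, repeatedly replace two balls whose doubles meet by one ball containing both.

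\section{Compactness and the Palais--Smale condition}\label{comp}

For $A\ge1$ and $\mu\ge0$ we define $C^1$ functionals on $X$ by
$$\ell_A(\phi)=\int_M\zeta\Big(\frac{|\phi|}A\Big)|\phi|^q,\qquad J_\mu(\phi)=J(\phi)-\frac\mu q\ell_A(\phi)=\int_MH(|\phi|)-\frac12Q(\phi),$$
where $H(a)=\frac1qa^q(1-\mu\zeta(a/A))$. Fix $\mu_0>0$, independent of $A$, so small that $(1-\mu_0)^n>\frac34$ and that for all $\mu\in[0,\mu_0]$ and $a>0$
\begin{equation}\label{H}
H''(a)>0,\qquad \tfrac12a^{q-1}\le H'(a)\le a^{q-1},\qquad qH(a)-aH'(a)\ge0 .
\end{equation}
The last inequality holds because $\zeta'\ge0$.

\begin{proposition}\label{apriori}
Let $E>0$. Let $\phi$ range over all critical points of the functionals $J_\mu$, with $A\ge1$ and $\mu\in[0,\mu_0]$, which satisfy $\|\phi\|_q\le E$. Then the functions $|\phi|^q$ are uniformly integrable.
\end{proposition}

\begin{proof}
For such a critical point, $\psi:=H'(|\phi|)\phi/|\phi|$ lies in $G\phi+\ker L$. By \eqref{H}, $|\psi|^p$ is comparable to $|\phi|^q$, and
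$$L\psi=\phi=V\psi,\qquad 0\le V\le C|\psi|^{p-2},\qquad \|\psi\|_p+\|\nabla\psi\|_q\le C.$$
In this proof constants may depend on $E$. Suppose that the claim fails. Then there are such spinors $\psi_j$ and a number $\kappa_1>0$ with $\int_{\{|\psi_j|>j\}}|\psi_j|^p\ge\kappa_1$. We may assume that $\psi_j\to\psi_0\in L^p$ a.e. Put
$$s=\frac{2n}{n+7/4}.$$
Since $n\ge4$, we have $\frac n{n-1}<s<2$.

\medskip
\noindent{\bf Step 1:} \emph{The largest scale of concentration.}
Fix a small $\kappa\in(0,\kappa_1)$, and then $R$ with $\int_{\{|\psi_0|\ge R\}}|\psi_0|^p\le\kappa/2$. For large $j$ choose $T_j>R$ with
\begin{equation}\label{T}
\int_{\{R<|\psi_j|<T_j\}}|\psi_j|^p\le\kappa\le\int_{\{R<|\psi_j|\le T_j\}}|\psi_j|^p .
\end{equation}
By bounded convergence and the choice of $R$, we have $T_j\to\infty$. Write $T_j=\eps^{-(n-1)/2}$, so that $\eps\to0$. We drop the index $j$ from now on.

The potential $U=V1_{\{R<|\psi|<T\}}$ satisfies $\|U\|_n^n\le C\kappa$, and
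$$(L+\Pi-U)\psi=V1_{\{|\psi|\ge T\}}\psi+\big(V1_{\{|\psi|\le R\}}\psi+\Pi\psi\big).$$
The first term on the right has $L^{s_*}$ norm at most $CT^{1-p/s}$. The term in brackets is uniformly bounded. If $\kappa$ is small enough, Lemma \ref{small} with $r=s$ and $r=2n$ gives
\begin{equation}\label{split}
\psi=\psi'+\psi'',\qquad \|\psi'\|_s\le C\eps^{\frac ns-\frac{n-1}2},\qquad\|\psi''\|_{2n}\le C.
\end{equation}

\medskip
\noindent{\bf Step 2:} \emph{Estimates at an intermediate scale.}
Let $\rho=\eps^{3/5}$ and
$$\mathcal B=\Big\{x:\int_{B_{2\rho}(x)}|\psi|^p>\kappa_0\Big\},$$
with $\kappa_0$ from Lemma \ref{reg}. For $x\notin\mathcal B$, that lemma and \eqref{split} give $|\psi(x)|\le C\rho^{-(n-1)/2}$ and
\begin{equation}\label{neck}
\int_{B_\rho(x)}\big(|\psi||\nabla\psi|+|\psi|^p\big)\le C(\eps/\rho)^{11/4}+C\rho^{n-2}\le C\eps^{11/10}.
\end{equation}
The pointwise bound also gives
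$$\int_{\{|\psi|\le2|\psi'|\}\setminus\mathcal B}|\psi|^p\le C\rho^{-\frac{(n-1)(p-s)}2}\|\psi'\|_s^s\le C(\eps/\rho)^{\frac{(n-1)(p-s)}2}\to0 .$$
Where $|\psi|>2|\psi'|$ we have $|\psi|\le2|\psi''|$, and $2n>p$. Hence the functions $|\psi|^p1_{M\setminus\mathcal B}$ are uniformly integrable, and $\limsup\int_{\{|\psi|>R\}\setminus\mathcal B}|\psi|^p\le\kappa/2$. By \eqref{T} and $T^{p-2}=1/\eps$, we obtain for large $j$
\begin{equation}\label{lower}
\int_{\mathcal B}|\psi|^2\ge\eps\int_{\mathcal B\cap\{|\psi|\le T\}}|\psi|^p\ge\frac{\kappa\eps}4 .
\end{equation}

\medskip
\noindent{\bf Step 3:} \emph{The Pohozaev identity.}
The set $\mathcal B$ is covered by a bounded number of balls of radius $4\rho$. After merging, it is covered by a bounded number of balls $B_l$, with centres $z_l$ and radii comparable to $\rho$, whose doubles are disjoint. Let $\vartheta_l$ be a radial cut-off function which equals $1$ on $B_l$ and is supported in its double. Put
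$$\vartheta=\sum_l\vartheta_l,\qquad Y=\frac12\sum_l\vartheta_l\nabla d(z_l,\cdot)^2 .$$
Then $Y$ is a gradient field, $|Y|\le C\rho\vartheta$, and $\nabla Y=\vartheta\,\mathrm{Id}+\mathcal E$. The error satisfies $|\mathcal E|\le C\rho^2$ on the balls $B_l$, and $|\mathcal E|\le C$ on the surrounding annuli, which do not meet $\mathcal B$. By \eqref{neck},
$$\int_M|\mathcal E|\big(|\psi||\nabla\psi|+|\psi|^p\big)\le C\rho^2+C\eps^{11/10}\le C\eps^{11/10}.$$
Lemma \ref{poh} therefore yields
$$\int_M(\vartheta\la+Y\la)|\psi|^2=(n+1)\int_M\vartheta\big(qH(|\phi|)-|\phi|H'(|\phi|)\big)+O(\eps^{11/10}).$$
The integral on the right is nonnegative by \eqref{H}. Since $\la<0$, the left side is at most $-c\eps$ by \eqref{lower}. This is impossible for small $\eps$.
\end{proof}

\begin{lemma}\label{PS}
Fix $A$. Suppose that $\mu_j\to\mu$ in $[0,\mu_0]$, that $J(\phi_j)\to c$, that $J'_{\mu_j}(\phi_j)\to0$ in $X^*$, and that $\ell_A(\phi_j)\le\frac34S$. Then a subsequence converges in $X$ to a critical point $\phi$ of $J_\mu$, and $\|\phi\|_q^q\le2nc$.
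\end{lemma}

\begin{proof}
By \eqref{H}, $2J(\phi_j)-J'_{\mu_j}(\phi_j)[\phi_j]\ge\frac1n\|\phi_j\|_q^q$. This gives boundedness, and also the last assertion once convergence is known. Let $H_j$ correspond to $\mu_j$. By the Hahn--Banach theorem,
$$H_j'(|\phi_j|)\phi_j/|\phi_j|=G\phi_j+h_j+o(1)\quad\text{in }L^p,$$
with $h_j$ bounded in $\ker L$. The right side converges a.e.\ along a subsequence. By \eqref{H}, so does $\phi_j$, and we call its limit $\phi\in X$.

Let $v_j=\phi_j-\phi$, and assume $\|v_j\|_q^q\to b$. The sets $E_j=\{|v_j|>2A+|\phi|\}$ have measure tending to zero, and $|\phi_j|\ge2A$ on them. By dominated convergence, $v_j-\phi_j1_{E_j}\to0$ in $L^q$. Hence $b\le\limsup\ell_A(\phi_j)\le\frac34S$. Testing $J'_{\mu_j}(\phi_j)$ with $v_j$ and using Lemma \ref{cc}(i), we get
$$(1-\mu)b=\lim Q(v_j)\le(b/S)^{1/n}b .$$
Since $(1-\mu)^n>\frac34$, it follows that $b=0$.
\end{proof}

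\begin{proposition}\label{deform}
Let $c_*>0$ and $0<\beta<\mu_0S/(8q)$. Suppose that $J$ has no critical value in $[c_*-\beta,c_*+\beta]$. For every sufficiently large $A$ there are a continuous flow $\eta_\tau$ on $X$, along which $J$ does not increase, and a time $\tau_*>0$ with the following property. Put
$$\mathcal O=\{J<c_*-\beta\}\cup\{\ell_A>S/2\}.$$
If $J(\phi)\le c_*+\beta$, then $\eta_{\tau_*}(\phi)\in\mathcal O$. If in addition $J(\phi)<c_*-\beta$ or $\ell_A(\phi)\ge\frac34S$, then $\eta_\tau(\phi)\in\mathcal O$ for all $\tau\ge0$.
\end{proposition}

\begin{proof}
By Proposition \ref{apriori}, for large $A$ every critical point of $J_\mu$ with $\mu\in[0,\mu_0]$ and $\|\phi\|_q^q\le2n(c_*+\beta)$ satisfies $\ell_A(\phi)<S/4$. Let
$$\mathcal W=\{|J-c_*|\le\beta,\ \ell_A\le\tfrac34S\}.$$
By Lemma \ref{PS} there is $\delta>0$ such that $\|J'\|\ge2\delta$ on $\mathcal W$, and such that $\|J_\mu'\|\ge2\delta$ on $\mathcal W\cap\{\ell_A\ge S/4\}$ for all $\mu\in[0,\mu_0]$. At a point of the latter set, separate the segment $\{J'_\mu(\phi)\}_\mu$ from the open ball of radius $2\delta$ in $X^*$. As $X$ is reflexive, this gives a unit vector on which both $J'(\phi)$ and $J'_{\mu_0}(\phi)$ are at most $-2\delta$.

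A partition of unity, with the zero vector used off $\mathcal W$, now produces a locally Lipschitz field $\mathcal V$ with $\|\mathcal V\|_q\le1$ and
$$J'[\mathcal V]\le0\ \text{ on }X,\qquad J'[\mathcal V]\le-\delta\ \text{ on }\mathcal W,\qquad J_{\mu_0}'[\mathcal V]\le0\ \text{ on }\{\ell_A\ge S/4\}.$$
Let $\eta_\tau$ be its flow, and consider a trajectory in $\{J\le c_*+\beta\}$. If $\ell_A$ falls from $\frac34S$ to $\frac12S$, then $J$ falls by at least $\mu_0S/(4q)>2\beta$. This proves the second assertion. The first follows from it, because the trajectory is outside $\mathcal W$ at some time not later than $\tau_*:=3\beta/\delta$.
\end{proof}

\section{Key Energy Estimates}\label{KER}

In this section we construct the family of test spinors. All constants are independent of the number $k$ of bubbles.

Fix a smooth triangulation of $M$ and a map $f:M\to\R^{n-1}$ which is affine on each simplex and sends any $n$ vertices to affinely independent points. Put $\Gamma_y=f^{-1}(y)$. Inside an $n$-simplex the fibres are parallel segments. Since $f$ is injective on each facet, every barycentric coordinate has nonzero derivative along them. Each $\Gamma_y$ is thus a union of a bounded number of uniformly bi-Lipschitz arcs. In particular, if $F\subset\Gamma_y$ is $r$-separated, then
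\begin{equation}\label{count}
\#\big(F\cap B_{ar}(x)\big)\le Ca\qquad\text{for all }x\in M,\ a\ge1 .
\end{equation}

\subsection{An attractive spinor field}

\begin{lemma}\label{pol}
There are $c_0,\rho_0>0$ and spinor fields $\Xi=\Xi_{y,\rho}$ on $M$, depending continuously on $(y,\rho)\in\R^{n-1}\times(0,\rho_0]$, such that $\frac12\le|\Xi|\le2$ and
$$\ip{K(x,x')\Xi(x')}{\Xi(x)}\ge c_0\,\rho^{-1}d(x,x')^{2-n}$$
whenever $x,x'\in\Gamma_y$ and $0<d(x,x')\le c_0\rho$.
\end{lemma}

\begin{proof}
The real rank of $\Sigma M$ exceeds $n$, so there is a smooth unit spinor field $\xi$.

\medskip
\noindent{\bf Step 1:} \emph{Rotation inside the simplices.}
Consider a closed $n$-simplex with barycentric coordinates $b_0,\dots,b_n$. Choose smooth orthonormal vector fields $e_\parallel,e_\perp$ on it, with $e_\parallel$ tangent to the fibres and $\alpha:=db_0(e_\parallel)>0$. Put
$$\chi=\prod_{l=0}^n\zeta(b_l/\rho)^2,\qquad \varpi=\cos(b_0/\rho)\,e_\perp\cdot\xi-\sin(b_0/\rho)\,e_\parallel\cdot e_\perp\cdot\xi .$$
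Then $\chi\varpi$ is a smooth spinor field on $M$, and $|\chi\varpi|+\rho|\nabla(\chi\varpi)|\le C\sqrt\chi$. The spinors $\xi$, $\varpi$ and $e_\parallel\cdot\varpi$ are orthonormal, and $\rho\nabla_{e_\parallel}\varpi=-\alpha e_\parallel\cdot\varpi+O(\rho)$. Therefore
\begin{equation}\label{rot}
\rho\,\ip{e_\parallel\cdot\nabla_{e_\parallel}(\chi\varpi)}{\xi+\chi\varpi}=\alpha\chi^2+O(\rho).
\end{equation}

\medskip
\noindent{\bf Step 2:} \emph{Expansion near the faces.}
Let $F_{y,\rho}$ be the set of points of $\Gamma_y$ at which $\min_lb_l\le2\rho$. It is covered by a bounded number of balls of radius $C\rho$. Merge these balls. On each resulting ball, with centre $z$, take the field $\frac1{2\rho}\nabla d(z,\cdot)^2$, and cut it off in the double ball. For small $\rho$ this gives a vector field $W$ with
\begin{gather*}
|W|+\rho|\nabla W|+\rho^2|\nabla^2W|\le C,\\
\rho\ip{\nabla_eW}e>\tfrac12\quad\text{on }F_{y,\rho}\text{ for all unit vectors }e.
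\end{gather*}
These conditions are convex in $W$. After enlarging $C$, they persist when $(y,\rho)$ is perturbed, since $(y,\rho)\mapsto F_{y,\rho}$ has a closed graph. A partition of unity in $(y,\rho)$ thus makes $W$ depend continuously on the parameters.

\medskip
\noindent{\bf Step 3:} \emph{Conclusion.}
For a small constant $\delta>0$ let
$$\Xi=\xi+\chi\varpi-\delta\,W\cdot\xi,\qquad \mathcal T(e)=\rho\ip{e\cdot\nabla_e\Xi}\Xi .$$
Then $\frac12\le|\Xi|\le2$ and $|\nabla^l\Xi|\le C\rho^{-l}$ for $l\le2$. Let $x\in\Gamma_y$. Let $e$ be any unit vector at $x$ if $\chi(x)=0$, and let $e=\pm e_\parallel$ if $\chi(x)>0$. By \eqref{rot},
$$\mathcal T(e)=\alpha\chi^2+\delta\rho\ip{\nabla_eW}e+O(\delta\sqrt\chi+\delta^2+\rho).$$
If $\chi(x)=1$, the first term dominates. If $\chi(x)<1$, then $x\in F_{y,\rho}$, so the second term exceeds $\delta/2$, while $C\delta\sqrt\chi\le\alpha\chi^2+C'\delta^{4/3}$. We can therefore fix $\delta$, and then $\rho_0$, so that $\mathcal T(e)\ge\delta/4$ in all cases.

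Now let $x'\in\Gamma_y$ with $0<d=d(x,x')\le c_0\rho$, and let $e$ be the direction in the definition of $K$. If $\chi(x)>0$ and $c_0$ is small, then $x'$ lies in the same simplex as $x$, hence on the same segment, and $e=\pm e_\parallel+O(d)$. So $\mathcal T(e)\ge\delta/8$ whether or not $\chi(x)$ vanishes. Taylor's formula gives
$$-\ip{e\cdot P\Xi(x')}{\Xi(x)}=(d/\rho)\,\mathcal T(e)+O(d^2/\rho^2),$$
and the lemma follows for small $c_0$.
\end{proof}

\subsection{Chains of bubbles}

Let $\mathrm{Conf}_k$ be the space of $k$-tuples $\bx=(x_1,\dots,x_k)$ of distinct points of $M$. Write $d_{ij}=d(x_i,x_j)$, $d_i=\min_{j\ne i}d_{ij}$ and $r=r(\bx)=\min_id_i$. Define
$$Z_k=\{\bx\in\mathrm{Conf}_k: f(x_1)=\dots=f(x_k)\}.$$
By \eqref{count}, $r\le C/k$ on $Z_k$. Let $R_0\ge2$ be a large constant and $\theta_0$ a small one, both fixed below, and let $k$ be large. For $\bx\in Z_k$ and $0<\eps\le\theta_0r$ put
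$$m_i=\max\Big\{2-\frac{d_i}r,\frac1k\Big\},\qquad \eps_i=\eps\,m_i^{\frac2{n-1}},\qquad \xi_i=\frac{\Xi(x_i)}{|\Xi(x_i)|},$$
where $\Xi=\Xi_{y,\rho}$ with $y=f(x_1)$ and $\rho=R_0r/c_0$. In normal coordinates at $x_i$ let
$$\phi_i(v)=c_i\,\eps_i^{-\frac{n+1}2}\,\Phi_{\xi_i}(v/\eps_i)\,1_{\{|v|<r/3\}},$$
with $c_i>0$ chosen so that $\|\phi_i\|_q^q=S$. These spinors have disjoint supports. Finally, for $\bt\in I^k$ with $I=[\frac12,\frac32]$, set
$$\Theta(\bx,\eps,\bt)=(1-\Pi)\sum_{i=1}^kt_i\phi_i\in X.$$
The map $\Theta$ is continuous, and invariant under simultaneous permutations of $\bx$ and $\bt$.

\begin{proposition}\label{energy}
There are positive constants $R_0,\theta_0,c_1,C_1$ such that for all large $k$
$$J(\Theta(\bx,\eps,\bt))\le k\gamma-c_1\sum_i(t_i-1)^2-c_1\Big(\frac\eps{r(\bx)}\Big)^{n-1}+C_1k^{-\frac1{n-2}} .$$
\end{proposition}

\begin{proof}
Put $\theta=\eps/r$, $N=\sum m_i^2\ge2$ and $\delta=N\theta^{n-1}$. By H\"older's inequality, $kr\le C$ and $m_i\le1$, we have
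\begin{equation}\label{sums}
\sum_i\eps_i\le\theta rk\Big(\frac Nk\Big)^{\frac1{n-1}}\le C\Big(\frac\delta k\Big)^{\frac1{n-1}}\le C,\qquad \sum_i(\eps_i/r)^n\le\theta\delta .
\end{equation}

\noindent{\bf Estimate of the diagonal terms.}
We have $|\Phi_\xi(v)|=C(1+|v|^2)^{-(n+1)/2}$. So the truncation changes the Euclidean values of $\|\cdot\|_q^q$ and of the quadratic form by $O((\eps_i/r)^n)$. Since $|v|\Phi_\xi\in L^q(\R^n)$, the error in \eqref{normal} contributes $O(\eps_i)$. Hence
\begin{equation}\label{diag}
|c_i-1|+|Q(\phi_i)-S|\le C\eps_i+C(\eps_i/r)^n .
\end{equation}

\noindent{\bf Estimate of the interaction.}
With a dimensional constant $a_n>0$, we have in the same coordinates
\begin{gather*}
\int\phi_i=\eps_i^{\frac{n-1}2}\big(a_n\xi_i+O(\sqrt\theta)\big),\qquad \int|\phi_i|\le C\eps_i^{\frac{n-1}2},\\
\int|v||\phi_i|\le C\eps_i^{\frac{n+1}2}\log\frac r{\eps_i}\le C\eps_i^{\frac{n-1}2}r\sqrt\theta .
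\end{gather*}
By \eqref{kernel} it follows that for $i\ne j$
$$\int\ip{G\phi_j}{\phi_i}=\eps^{n-1}m_im_j\Big[a_n^2\ip{K(x_i,x_j)\xi_j}{\xi_i}+O\big(\sqrt\theta\,d_{ij}^{1-n}+d_{ij}^{2-n}\big)\Big].$$
Since $n\ge4$, \eqref{count} gives for each $i$
$$\sum_{j\ne i}(r/d_{ij})^{n-2}\le C,\qquad\sum_{j:\,d_{ij}>R_0r}(r/d_{ij})^{n-1}\le CR_0^{2-n}.$$
We combine this with $2m_im_j\le m_i^2+m_j^2$. The error terms then sum to at most $C(\sqrt\theta+r)\delta$, and the main terms with $d_{ij}>R_0r$ sum to at most $CR_0^{2-n}\delta$ in absolute value.

By Lemma \ref{pol}, all main terms with $d_{ij}\le R_0r$ are positive. If $m_i>1/k$, then a nearest neighbour $x_j$ of $x_i$ satisfies $d_{ij}<2r$ and $m_j\ge m_i$. This pair contributes at least $cR_0^{-1}\theta^{n-1}m_i^2$. The indices with $m_i=1/k$ account for at most half of $N$. Altogether,
$$\sum_{i\ne j}t_it_j\int\ip{G\phi_j}{\phi_i}\ge\big(cR_0^{-1}-CR_0^{2-n}-C\sqrt\theta-Cr\big)\delta .$$
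We fix $R_0$ large, then take $\theta_0$ small and $k$ large. The right side is then at least $c'\delta$, with $c'>0$ independent of $\theta_0$ and $k$.

\medskip
\noindent{\bf Estimate of the projection.}
Let $\phi=\sum t_i\phi_i$. Then $Q(\Theta)=Q(\phi)$, and
$$\|\Pi\phi\|_\infty+\int|\phi|^{q-1}\le C\sum_i\eps_i^{\frac{n-1}2}\le C\sum_i\eps_i\le C.$$
Thus $\|\Theta\|_q^q\le S\sum t_i^q+C\sum\eps_i$.

\medskip
Collecting these estimates and using \eqref{sums} and \eqref{diag}, we find
$$J(\Theta)\le S\sum_i\Big(\frac{t_i^q}q-\frac{t_i^2}2\Big)-\Big(\frac{c'}2-C\theta_0\Big)\delta+C\Big(\frac\delta k\Big)^{\frac1{n-1}}.$$
On $I$ we have $S(t^q/q-t^2/2)\le\gamma-c(t-1)^2$. By Young's inequality, the last term is at most $\frac{c'}8\delta+Ck^{-1/(n-2)}$. The proposition follows for small $\theta_0$, because $\delta\ge\theta^{n-1}$.
\end{proof}

\section{Multiplicity of solutions}\label{mult}

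Throughout this section $k=2^h$ is fixed.

\subsection{A lower bound for the energy}

For $B\ge1$ let $\sigma_B(a)=\min\{2,\max\{0,B^{-1}\log a\}\}$. To $\phi\in L^q$ we associate the measure $\nu_\phi$ on $M\times[0,2]$ obtained by pushing $|\phi|^q\,dV$ forward under
$$x\mapsto\big(x,\sigma_B(|\phi(x)|)\big).$$
The map $\phi\mapsto\nu_\phi$ is continuous from $L^q$ to the weak topology of measures.

Near an interior point of an $n$-simplex, choose affine coordinates $(v',v_n)$ centred at that point in which $f=v'+\mathrm{const}$. We use $z=(v',v_n,\sigma-1)\in\R^{n+1}$ as coordinates on $M\times[0,2]$, valid for $|z|\le\varrho_0$, where $\varrho_0\le\frac12$.

Consider the rooted binary tree of depth $h$, with leaves $1,\dots,k$. Let $\mathbb T\cong(\mathbb S^n)^{k-1}$ be the set of all assignments $u=(u_w)$ of unit vectors in $\R^{n+1}$ to the vertices $w$ other than the root, such that siblings receive opposite vectors. Let $w(i,l)$ be the ancestor of the leaf $i$ at depth $l$, and put
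$$y_i(u)=\varrho_0\sum_{l=1}^h4^{-l}u_{w(i,l)} .$$
These points are at mutual distance greater than $4\varrho$, where $\varrho:=4^{-h-1}\varrho_0$. The automorphism group $\mathcal P$ of the tree has order $2^{k-1}$. It acts freely on $\mathbb T$ and permutes the $y_i$.

The functions $\chi_i(z)=1-\zeta(|z-y_i(u)|/\varrho)$ have disjoint supports in $\{|z|<\varrho_0\}$. For a finite measure $\nu$ define
$$\mathcal F(\nu,u)=\Big(\int\chi_i\,d\nu-S,\ \int(z-y_i(u))\,\chi_i\,d\nu\Big)_{i=1}^k\in(\R^{n+2})^k .$$

\begin{lemma}\label{link}
Let $\beta>0$. For all sufficiently large $B$ the following holds. If $\phi\in X$, $u\in\mathbb T$, $\mathcal F(\nu_\phi,u)=0$ and $w:=\|\phi\|_q^q-kS\le w_0$, then $w\ge0$ and
$$J(\phi)\ge k\gamma+\frac w{2n}-\beta,\qquad \ell_A(\phi)\le S/4\quad\text{for all }A\ge e^{2B}.$$
\end{lemma}

\begin{proof}
We have $w=\int(1-\sum\chi_i)\,d\nu_\phi$. So $w\ge0$, and the set $\{|\sigma-1|\ge\frac12\}$ has mass at most $w_0$. This gives the bound on $\ell_A$.

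The bound on $J$ is equivalent to $Q(\phi)\le\|\phi\|_q^q+2\beta$. Suppose that it fails for pairs $(\phi_j,u_j)$ with $B_j\to\infty$. We may assume that $u_j\to u$ and $\nu_{\phi_j}\rightharpoonup\nu$. Then $\mathcal F(\nu,u)=0$ and $\int(1-\sum\chi_i)\,d\nu\le S/4$.

\medskip
\noindent{\bf Claim:} \emph{No atom of $\nu$ has mass greater than $S$.}

Let $z$ be an atom of mass $a>S$. Then $a\chi_i(z)>\frac34S$ for some $i$. The rest of the measure $\chi_i\nu$ has mass less than $S/4$ and lies within distance $2\varrho$ of $y_i$. Since $\chi_i\nu$ has barycentre $y_i$, we get $|z-y_i|\le\frac23\varrho$. Thus $\chi_i(z)=1$ and $a\le S$, a contradiction.

\medskip
Let $\delta>0$. By the claim and compactness, we can divide $[0,2]$ into consecutive intervals $I_0,\dots,I_m$ of positive length less than $\frac12$, so short that no measure $\nu(\,\cdot\times I_l)$ on $M$ has an atom greater than $S+\delta$. We choose each division point $\sigma$ so that $\nu(M\times\{\sigma\})=0$. Let $\phi_j^l$ be the restriction of $\phi_j$ to the set where $\sigma_{B_j}(|\phi_j|)\in I_l$.

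Thin neighbourhoods of the division points carry little mass. Hence Lemma \ref{cc}(ii) gives $Q(\phi_j)=\sum_lQ(\phi_j^l)+o(1)$. By \eqref{w0}, $Q(\phi_j^0)\le\|\phi_j^0\|_q^q$. For $l\ge1$ we have $\phi_j^l\to0$ in $L^1$, so Lemma \ref{cc}(i) applies. Therefore
$$\limsup Q(\phi_j)\le(1+\delta/S)^{1/n}\lim\|\phi_j\|_q^q .$$
For small $\delta$ this is a contradiction.
\end{proof}

\subsection{The intersection number}

Let $\mathcal A(\bx)$ be the class of $(f(x_1),\dots,f(x_k))$ in $(\R^{n-1})^k$ modulo the diagonal. Its zero set in $\mathrm{Conf}_k$ is $Z_k$. On the compact space $M^k\times[0,2]\times I^k\times\mathbb T$ consider the map $(\mathcal A,\mathcal F^0)$, where
$$\mathcal F^0(\bx,\sigma,\bt,u)=\mathcal F\Big(S\sum_it_i^q\delta_{(x_i,\sigma)},\,u\Big).$$
Its source and target both have dimension $2nk+k-n+1$. It is equivariant under $\mathcal G=\mathfrak S_k\times\mathcal P$, where the symmetric group $\mathfrak S_k$ permutes the pairs $(x_i,t_i)$.

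\begin{lemma}\label{model}
The zeros of $(\mathcal A,\mathcal F^0)$ form a single free orbit of $\mathcal G$. They are nondegenerate, and they satisfy $\bx\in\mathrm{Conf}_k$, $\sigma=1$ and $t_i=1$ for all $i$.
\end{lemma}

\begin{proof}
At a zero, each of the $k$ disjoint supports of the $\chi_i$ contains one of the $k$ points $(x_j,\sigma)$, and hence exactly one. After relabelling, the equations give $(x_i,\sigma)=y_i(u)$ and $t_i=1$.

Let $\pi:\R^{n+1}\to\R^n$ omit the coordinate $v_n$, and let $\mathbf e$ be a unit vector in its kernel. Since $\mathcal A(\bx)=0$, the points $\pi y_i(u)$ all coincide. For a vertex $w$ of depth $l$, the mean of the $y_i$ below $w$ minus the mean of the $y_i$ below its parent equals $\varrho_04^{-l}u_w$. So the $\pi y_i$ coincide if and only if $u_w=\pm\mathbf e$ for every $w$, and in that case $\sigma=1$. This gives $k!\,2^{k-1}=|\mathcal G|$ zeros, on which $\mathcal G$ acts freely.

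Near a zero, each $\chi_i$ equals $1$ at its own point. The linearized equations therefore give $\dot\bt=0$, $(\dot x_i,\dot\sigma)=\dot y_i$ and, as above, $\pi\dot u_w=0$. Since $\dot u_w\perp\mathbf e$, the whole tangent vector vanishes.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
\begin{proof}
Let $\beta=C_1k^{-1/(n-2)}$. Take $h$ so large that $k\ge4$, that Proposition \ref{energy} applies, and that
\begin{equation}\label{beta}
\beta<\min\Big\{\frac{\mu_0S}{8q},\ \frac{w_0}{4n},\ \frac{c_1}8,\ \frac{c_1\theta_0^{n-1}}2\Big\}.
\end{equation}
By Section \ref{pre}, it suffices to show that $J$ has a critical value in $[k\gamma-\beta,k\gamma+\beta]$. Suppose that it has none.

\medskip
\noindent{\bf Step 1:} \emph{Choice of $B$.}
Put $\sigma(\eps)=\sigma_B(\eps^{-(n+1)/2})$. We claim that
\begin{equation}\label{close}
\mathcal F(\nu_{\Theta(\bx,\eps,\bt)},u)-\mathcal F^0(\bx,\sigma(\eps),\bt,u)\to0\quad\text{as }B\to\infty,
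\end{equation}
uniformly for $\bx\in Z_k$, $0<\eps\le\theta_0r(\bx)$, $\bt\in I^k$ and $u\in\mathbb T$. Note that each $\eps_i$ is comparable to $\eps$, with constants depending only on $k$.

If $\sigma(\eps)\le\frac14$, then for large $B$ both measures vanish on the supports of the $\chi_i$. If $\sigma(\eps)\ge\frac14$, then $\eps\to0$ uniformly as $B\to\infty$, and so does $\|\Pi\phi_i\|_\infty$. Outside $B_{R\eps_i}(x_i)$ the mass of $|\phi_i|^q$ is $O(R^{-n})$. On the part of its support inside that ball, $\log|\Theta|=\log\eps^{-(n+1)/2}+O_{k,R}(1)$. Letting $B\to\infty$ and then $R\to\infty$ proves \eqref{close}.

Let $\mathcal U$ be a small closed invariant neighbourhood of the zeros in Lemma \ref{model}. We choose it so that on $\mathcal U$ the function $r(\bx)$ is bounded below, $|\sigma-1|\le\frac12$, $\bt$ is interior to $I^k$, and $S\sum t_i^q\le kS+w_0/2$. Off $\mathcal U$, the norm of $(\mathcal A,\mathcal F^0)$ has a positive lower bound, which does not depend on $B$.

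Fix $B$ so large that Lemma \ref{link} holds and the difference in \eqref{close} is smaller than this bound. Increasing $B$ if necessary, we also have $\eps<\theta_0r(\bx)$ whenever $(\bx,\sigma(\eps),\bt,u)\in\mathcal U$, and $\|\Theta\|_q^q<kS+w_0$ if in addition $\bx\in Z_k$.

\medskip
\noindent{\bf Step 2:} \emph{The deformation.}
Apply Proposition \ref{deform} with $c_*=k\gamma$ and some $A\ge e^{2B}$. As $\eps\to0$, we have $\ell_A(\Theta)\to S\sum t_i^q\ge S$ uniformly. So we can fix $\eps_*>0$ with $\sigma(\eps_*)=2$ and $\ell_A(\Theta)\ge\frac34S$ whenever $\eps=\eps_*$. The set
$$\mathcal D=\{(\bx,\eps,\bt):\ \bx\in Z_k,\ \eps_*\le\eps\le\theta_0r(\bx),\ \bt\in I^k\}$$
is compact. Let $\partial\mathcal D$ be the subset on which $\eps=\eps_*$, or $\eps=\theta_0r(\bx)$, or $\bt\in\partial I^k$.

By Proposition \ref{energy} and \eqref{beta}, $J(\Theta)\le k\gamma+\beta$ on $\mathcal D$, and $J(\Theta)<k\gamma-\beta$ on the last two parts of $\partial\mathcal D$. Consequently
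\begin{equation}\label{exit}
\eta_{\tau_*}\Theta(\mathcal D)\subset\mathcal O,\qquad \eta_\tau\Theta(\partial\mathcal D)\subset\mathcal O\quad\text{for all }\tau\ge0 .
\end{equation}

\medskip
\noindent{\bf Step 3:} \emph{The contradiction.}
On $\mathcal D\times\mathbb T$ define $\mathcal F_\tau=\mathcal F(\nu_{\eta_\tau\Theta},u)$ for $0\le\tau\le\tau_*$. Let $\mathcal F_{-1}=\mathcal F^0(\bx,\sigma(\eps),\bt,u)$, and interpolate linearly for $-1\le\tau\le0$. Let $\mathcal Z$ be the set of zeros of this homotopy at which either $\tau\le0$, or $\tau\ge0$ and $\|\eta_\tau\Theta\|_q^q\le kS+w_0$. This set is compact.

By Step 1, the zeros with $\tau\le0$ lie in $\mathcal U$, and those with $\tau=0$ satisfy the mass condition strictly. Consider a point of $\mathcal Z$ with $\tau\ge0$. Lemma \ref{link} shows that $\eta_\tau\Theta\notin\mathcal O$. Since $J(\eta_\tau\Theta)\le k\gamma+\beta$, it also shows that $w\le4n\beta<w_0$. Hence $\mathcal Z$ is open in the set of all zeros. By \eqref{exit}, it has no point over $\partial\mathcal D$ and no point with $\tau=\tau_*$.

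The group $\mathcal G$ acts freely on the open manifold
$$\mathcal N=\{(\bx,\eps,\bt,u):\ \bx\in\mathrm{Conf}_k,\ \eps_*<\eps<\theta_0r(\bx),\ \bt\in\operatorname{int}I^k,\ u\in\mathbb T\}.$$
By Tietze's theorem and averaging, we extend $\mathcal F_\tau$ to a continuous equivariant homotopy on $\mathcal N$, keeping the formula for $\mathcal F_{-1}$. The extension adds no zeros to $(\mathcal A,\mathcal F_\tau)$, because $\mathcal A$ vanishes only over $Z_k$.

Thus $(\mathcal A,\mathcal F_\tau)$ is a homotopy of sections of a vector bundle over $\mathcal N/\mathcal G$ whose rank equals the dimension of the base. The set $\mathcal Z/\mathcal G$ is a compact and relatively open part of its zero set. The mod $2$ intersection number with the zero section, localized at this part, is therefore independent of $\tau$. It equals $1$ at $\tau=-1$ by Lemma \ref{model}, and $0$ at $\tau=\tau_*$. This contradiction proves the theorem.
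\end{proof}

\section{Appendix}\label{app}

Here $\phi$ is a critical point of $J_\mu$ with $\mu\in[0,\mu_0]$, and $\psi$, $V$ and $s$ are as in the proof of Proposition \ref{apriori}.

\begin{lemma}\label{reg}
There are $\kappa_0,\rho_1,C>0$, independent of $\phi$, $A$ and $\mu$, such that if $\rho\le\rho_1$ and $\int_{B_{2\rho}(x)}|\psi|^p\le\kappa_0$, then
$$\sup_{B_\rho(x)}|\psi|+\rho^{1-\frac n2}\|\nabla\psi\|_{L^2(B_\rho(x))}\le C\rho^{-\frac ns}\|\psi\|_{L^s(B_{2\rho}(x))}\le C'\rho^{-\frac{n-1}2}.$$
In particular $\psi\in L^\infty\cap W^{1,2}$.
\end{lemma}

\begin{proof}
The second inequality is H\"older's. The potential $U=(\la+V-i)1_{B_{2\rho}(x)}$ is small in $L^n$. For a cut-off function $\vartheta$ supported in $B_{2\rho}(x)$ we have
$$(D-i-U)(\vartheta\psi)=\nabla\vartheta\cdot\psi .$$
Lemma \ref{small} gives $\|\vartheta\psi\|_r\le C\|\nabla\vartheta\cdot\psi\|_{r_*}$ for any fixed finite list of admissible exponents $r$. After finitely many steps on shrinking balls, the $L^{4n}$ average of $\psi$ on $B_{3\rho/2}(x)$ is bounded by a constant times its $L^s$ average on $B_{2\rho}(x)$.

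Since $|D\psi|\le C(1+|\psi|^{p-2})|\psi|$ and $p-2=\frac2{n-1}<1$, the $L^{2n}$ average of $\rho D\psi$ on $B_{3\rho/2}(x)$ satisfies the same bound. The interior $W^{1,2n}$ estimate and Morrey's inequality finish the proof.
\end{proof}

\begin{lemma}\label{poh}
Let $Y$ be a smooth vector field and $(e_a)$ a local orthonormal frame. Then
$$\int_M\sum_a\ip{e_a\cdot\nabla_{\nabla_{e_a}Y}\psi}\psi=\int_M\big(2H(|\phi|)-|\phi||\psi|\big)\dv Y-\int_M(Y\la)|\psi|^2 .$$
\end{lemma}

\begin{proof}
The operator $\mathcal Y=\nabla_Y+\frac12\dv Y$ is skew-adjoint. The commutator $[D,\mathcal Y]$ equals $\sum_ae_a\cdot\nabla_{\nabla_{e_a}Y}$ plus Clifford multiplication by a linear combination of $\mathrm{Ric}(Y)$ and $\nabla\dv Y$. The latter term is pointwise skew. So the left side equals $2\int\ip{D\psi}{\mathcal Y\psi}$, first for smooth spinors and then, by density, in $W^{1,2}$.

Now insert $D\psi=\la\psi+\phi$. The Legendre transform $H^*$ satisfies $H^*(|\psi|)=|\phi||\psi|-H(|\phi|)$ and $Y(H^*(|\psi|))=\ip\phi{\nabla_Y\psi}$. An integration by parts gives the right side.
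\end{proof}

\end{document}
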